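# A generic converse to Arnold's stability criterion for two-dimensional Euler flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider steady Euler flows on a fixed flat torus or planar domain that have a hyperbolic stagnation point and whose vorticity increases with the stream function. Under a nondegeneracy and a twist condition, we prove that for an open and dense set of such flows the number of unstable eigenvalues equals the Morse index of Arnold's second variation of the energy. Thus Arnold's sufficient condition for linear stability is generically necessary. No symmetry, smallness or explicit formula is assumed. The main step is a rigidity theorem for neutral modes at a saddle point.

## 1. Introduction

Arnold [1] showed that a steady planar flow is linearly stable if the second variation of the energy among isovortical flows is definite. Is the flow unstable when this form is indefinite, and if so, how many unstable eigenvalues are there? The best previous answers known to us are the following.

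* **Sinusoidal shear flows.** For $\psi=\cos(k\cdot x)$, the Morse index is the number of lattice points in the open disc of radius $|k|$ that are not on the line $\mathbb Rk$. This bounds the number of unstable eigenvalues (Latushkin, Li and Stanislavova [10]). Dullin, Marangell and Worthington [5] proved instability for all but finitely many $k$. They observed numerically that the bound is attained, and asked about non-parallel flows. Dullin and Marangell [4] proved equality for primitive $k$ by separation of variables.
* **General flows.** Lin [12] proved that a nondegenerate form of *odd* index forces a real unstable eigenvalue. The index formula of Lin and Zeng [14] splits the index between unstable eigenvalues and neutral eigenvalues of nonpositive signature, but does not exclude the latter. Grillakis [7] and Lin and Zeng [14] destabilise such embedded eigenvalues by abstract perturbations of the operator, which need not come from steady flows. Related results for the Schrödinger equation assume a Fermi golden rule condition [3].
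* **Particular non-parallel flows.** Instability is known for certain cat's-eye flows [6], for the Kelvin–Stuart vortices [11], and, by a computer-assisted proof, for the Taylor–Green vortex [2].

We show that the equality observed in [5] is the generic law for a large class of non-parallel flows.

### Setting

Let $M$ be a flat torus or a smooth, bounded, simply connected planar domain. The Euler equation is
$$\partial_t\omega+\{\psi,\omega\}=0,\qquad \omega=-\Delta\psi,\qquad \{f,g\}=f_xg_y-f_yg_x,$$
with $\psi$ periodic or $\psi|_{\partial M}=0$. Write $G=(-\Delta)^{-1}$, with the mean removed on the torus.

A *flow* is a smooth Morse function $\psi$, with no critical point on $\partial M$, such that locally $\omega=F(\psi)$ with $F$ smooth and $m:=F'(\psi)\ge0$. It is *monotone* if $m>0$ everywhere. Laplace eigenfunctions correspond to constant $m$. For the opposite sign $m<0$, Arnold's form is always definite.

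A *separatrix* is a component of a level set that contains a saddle. The separatrices divide $M$ into *cells*: discs around centres, annuli between two separatrices (*channels*), and an annulus along $\partial M$. In each cell, $T(E)$ denotes the period of the streamline $\psi=E$. It tends to infinity at separatrices, so it has a critical point in each channel. We assume:

**(S)** There is a saddle. On the torus, some regular streamline is non-contractible. (On the torus both statements hold whenever the critical values are distinct.)

**(T)** In each channel $T$ has exactly one critical point, and it is nondegenerate. We call that streamline a *fold*. In the other cells $T'\neq0$, including at centres and on $\partial M$. Neither a fold nor $\partial M$ is a trajectory of the form $x_0+a\cos\nu t+b\sin\nu t$.

Let $X=\{\psi,\cdot\}$, a skew-adjoint operator on $L^2(M)$. Let $P$ be the projection onto $\ker X$, which is the time average on streamlines, and let $\mathcal H=\ker P$. For a vorticity perturbation $w=\sqrt m f$, the linearised equation is
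$$\partial_tf=-XLf,\qquad L=1-K,\qquad K=\sqrt m\,G\sqrt m .$$
Isovortical perturbations correspond to $f\in\mathcal H$, and Arnold's second variation is $-\langle Lf,f\rangle$.

In a domain put $\mathcal H_0=\mathcal H$. On the torus we must remove a translation and its conjugate momentum. Take the $x$-axis along the homology class of the non-contractible streamlines. Then $y-Py$ is well defined, and we put
$$\eta=\sqrt m\,(y-Py),\qquad \tau=X\eta=\sqrt m\,\psi_x,\qquad \mathcal H_0=\mathcal H\cap\{\eta,\tau\}^\perp .$$
Note that $L\tau=0$. Let $\Pi$ be the orthogonal projection onto $\mathcal H_0$, and let $L_0=\Pi L|_{\mathcal H_0}$. Our last assumption is that the critical point is nondegenerate:

**(N)** $L_0$ is invertible. On the torus, also $\ker L\cap\mathcal H=\mathbb C\tau$.

The *index* $\kappa$ is the number of negative eigenvalues of $L_0$. It is finite because $K$ is compact. Let $N_u$ be the number of eigenvalues of $-XL$ with positive real part, counted with algebraic multiplicity.

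### The result

**Theorem.** *Fix $M$ and $2<p<\infty$. Let $\mathcal S$ be the set of monotone flows satisfying (S), (T) and (N), with the $W^{3,p}$ topology on $\psi$. Then $\kappa$ is locally constant on $\mathcal S$, we have $N_u\le\kappa$, and*
$$\{\psi\in\mathcal S:\ N_u(\psi)=\kappa(\psi)\}\quad\text{is open and dense in }\mathcal S .$$

**Corollary.** *A flow in $\mathcal S$ has a neighbourhood in $\mathcal S$ of spectrally stable flows if and only if Arnold's form is definite on $\mathcal H_0$. Among the remaining flows, an open dense set is exponentially unstable, and nonlinearly unstable in the $L^2$ norm of the velocity.*

The last assertion uses Lin's theorem [13] that an unstable eigenvalue with $L^2$ vorticity implies nonlinear instability in velocity. It is applied on the torus in the same way in [2].

Since $p$ is arbitrary, density holds in every $C^{1,\alpha}$ norm of the velocity with $\alpha<1$. The perturbation changes neither the domain nor the index.

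We do not prove density in $C^\infty$, and the theorem does not decide the stability of an individual flow of positive index. Condition (T) excludes modes trapped behind an extremum of the period, like those of [17]. We do not know whether it can be dropped. Section 6 gives examples in $\mathcal S$ of arbitrarily large index.

**Plan of the proof.** If $N_u<\kappa$, there is a neutral mode. It resonates with infinitely many streamlines near each separatrix and must be decoupled from all of them. We make the vorticity constant near the separatrices, and show that the decoupling cannot survive all further small changes of the vorticity profile.

## 2. Neutral modes

Fix a flow and $\sigma>0$, and put $D=X+i\sigma$. A *neutral mode* is a function $w\in L^r$, for some $r>1$, with
$$Dw=mX\phi,\qquad\phi=Gw .$$
In a cell, choose an angle $\theta$ with $X=\Omega\partial_\theta$, where $\Omega=2\pi/T$. The Fourier coefficients in $\theta$ then satisfy
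$$(k\Omega+\sigma)\,w_k=k\Omega\, m\,\phi_k. \tag{1}$$

A streamline $\gamma$, or a centre, is *resonant* if $\sigma T\in2\pi\mathbb Z$. For a resonant streamline put
$$\ell_\gamma(\phi)=\oint_\gamma e^{i\sigma t}\phi\,dt .$$
If $m>0$ on $\gamma$, then (1) forces $\ell_\gamma(\phi)=0$, since otherwise $w_k$ is not integrable. We call a neutral mode *silent* if $\ell_\gamma(\phi)=0$ on every resonant streamline with $T'\ne0$, even where $m=0$.

Let $X_0=\Pi X|_{\mathcal H_0}$ and $A=-X_0L_0$. The operator $X_0$ is skew-adjoint because $\eta,\tau\in\operatorname{Dom}X$. It is also injective. Indeed, if $f\in\mathcal H_0$ and $Xf=a\tau+b\eta$, then pairing with $\eta$ gives $b=0$, so $f=a\eta$ and hence $f=0$.

On the torus, $A$ is the operator induced by $-XL$ on $(\mathcal H\cap\eta^\perp)/\mathbb C\tau$. Since $XL$ kills $\tau$ and has range in $\mathcal H\cap\eta^\perp$, the operators $A$ and $-XL$ have the same nonzero eigenvalues with the same multiplicities.

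Let $\Sigma(\psi)$ be the set of $\sigma>0$ such that $Af=i\sigma f$ for some $f\neq0$ with $\langle Lf,f\rangle\le0$.

**Lemma 1.** *Let $\psi$ be a flow satisfying (S) and (N), and let $\psi_n\to\psi$ be flows converging in $W^{3,p}$.*

*(a) $N_u\le\kappa$. If $N_u<\kappa$, then $\Sigma(\psi)\neq\emptyset$.*

*(b) For large $n$, $\psi_n$ satisfies (S) and (N), $\kappa(\psi_n)=\kappa(\psi)$, and $N_u(\psi_n)\ge N_u(\psi)$.*

*(c) Suppose $N_u(\psi_n)=N_u(\psi)$ and $\sigma\in\Sigma(\psi)$. Along a subsequence there are $\sigma_n\in\Sigma(\psi_n)$ with $\sigma_n\to\sigma$. If the $m_n$ are uniformly bounded, corresponding neutral modes converge weakly in $L^2$ to a nonzero neutral mode.*

*Proof.* (a) The operator $iA$ is self-adjoint for the nondegenerate form $\langle L_0\cdot,\cdot\rangle$, which has $\kappa$ negative squares. By Pontryagin's theorem [16], $A$ has a nonpositive invariant subspace $V\subset\operatorname{Dom}A$ of dimension $\kappa$ on which its spectrum lies in $\operatorname{Re}\lambda\ge0$.

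Root vectors for $\lambda$ and $\lambda'$ are $L_0$-orthogonal unless $\lambda+\bar\lambda'=0$, and no nonpositive subspace has dimension $\kappa+1$. Hence *every* such $V$ contains all unstable root vectors, and $i\Sigma(\psi)$ lies in the spectrum of $A|_V$. Since $A$ is real and injective, (a) follows.

(b) We have $m_n=|\nabla\omega_n|/|\nabla\psi_n|\to m$ in $L^q$ for some $q>1$. So $K_n\to K$ in norm, and $\eta_n,\tau_n,X_n\tau_n$ converge in $L^2$. Regular streamlines converge, so $P_n\to P$ and $\Pi_n\to\Pi$ strongly. The compressions of the compact operators $K_n$ therefore converge in norm. This gives the claims about (N) and $\kappa$.

Take isometries $S_n:\mathbb C^\kappa\to V_n$ and write $A_nS_n=S_nB_n$. Pass to a weak limit $S$. Its range lies in $\mathcal H_0$, and
$$\langle KSa,Sa\rangle=\lim\langle K_nS_na,S_na\rangle\ge|a|^2\ge\|Sa\|^2 .$$
So $S$ is injective with nonpositive range. For smooth $\varphi$,
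$$\langle S_nB_na,\varphi\rangle=\langle L_{0,n}S_na,X_n\Pi_n\varphi\rangle\longrightarrow\langle L_0Sa,X\Pi\varphi\rangle .$$
It follows that $B_n\to B$ with $AS=SB$. Thus the range of $S$ is a subspace $V$ as in (a), and $B$ has exactly $N_u(\psi)$ eigenvalues with positive real part. This proves (b).

(c) The remaining eigenvalues of $B_n$ are now imaginary, and they converge to the remaining eigenvalues of $B$, which include $i\sigma$. The corresponding unit eigenvectors have a nonzero nonpositive weak limit. On the torus, add bounded multiples of $\tau_n$ to obtain eigenvectors $f_n\rightharpoonup f$ of $-X_nL_n$. Put $w_n=\sqrt{m_n}f_n$. The limit $\sqrt mf$ is nonzero because $\langle Kf,f\rangle\ge\|f\|^2>0$. ∎

## 3. A family of steady flows

Fix $\psi_0\in\mathcal S$. For each separatrix $C$, at level $E_C$, let $U_C$ be the component of $\{|\psi_0-E_C|<\delta\}$ containing $C$. There $\omega_0=F_C(\psi_0)$. Let $\mathcal B$ be the set of tuples $b=(b_C)$ with
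$$b_C\in C_c^\infty(E_C-\tfrac\delta2,E_C+\tfrac\delta2),\qquad -F_C'\le b_C'<1,\qquad \|b\|:=\sum_C\|b_C'\|_{L^1}<\varepsilon_0 .$$

**Lemma 2.** *For small $\delta$, and then small $\varepsilon_0$, there is a continuous map $b\mapsto\psi_b$ from $\mathcal B$ to $W^{3,p}$, sending $0$ to $\psi_0$, with the following properties.*

*(a) $\psi_b$ is a flow satisfying (S), (T) and (N). In $U_C$ we have $\omega_b=(F_C+b_C)(\psi_b)$, and $m_b>0$ elsewhere. The $m_b$ are uniformly bounded.*

*(b) The map is smooth into $C^\infty$ along finite-dimensional linear families.*

*(c) The $b$ with $\psi_b\in\mathcal S$ are dense. So are the **flat** $b$, meaning those for which each $F_C+b_C$ is constant near every saddle value of $\psi_b|_{U_C}$.*

*Proof. Construction.* Write $F_0(x,\cdot)$ for the local profile of $\psi_0$, extended smoothly past its values at centres and on the boundary. Define $b(x,\cdot)$ to be $b_C$ in $U_C$ and zero elsewhere.

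Let $Z=\ker(\Delta+m_0)$. By (N), an element of $Z$ with zero streamline averages is zero or, on the torus, a multiple of $\partial_x\psi_0$. We can therefore choose profiles $h_j(x,\cdot)$, each supported in a regular annulus, such that the functions $h_j(x,\psi_0)$, together with $\partial_x\psi_0$ on the torus, span a complement to the range of $\Delta+m_0$. Take $\delta$ so small that these annuli avoid the $U_C$. We solve
$$\Delta\psi+F_0(x,\psi)+b(x,\psi)+\sum_ja_jh_j(x,\psi)+a_0\,\partial_x\psi_0=0,\qquad\psi-\psi_0\perp Z \tag{2}$$
for $(\psi,a)$, omitting $a_0$ in a domain.

At $b=0$ the linearisation in $(\psi,a)$ is invertible, with $\psi\in W^{2,p}$ and target $L^p$. The map $\psi\mapsto b(x,\psi)$ has small size and small Lipschitz constant on a small ball in $W^{2,p}\subset C^1$. Indeed, $b'(x,\psi)$ is bounded, and by the coarea formula it is small in $L^1$ outside small discs around the saddles. The contraction principle gives $\psi_b$, with
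$$\|\psi_b-\psi_{\tilde b}\|_{W^{2,p}}+|a-\tilde a|\le C\|(b-\tilde b)(x,\psi_b)\|_{L^p}. \tag{3}$$

On the torus, $\psi_x$ has zero streamline averages, so multiplying (2) by $\psi_x$ and integrating gives $a_0=0$. Thus $\psi_b$ is a smooth steady state. We have $\nabla\omega_b=m_b\nabla\psi_b$, where $m_b$ is bounded and depends continuously on $b$ in measure. This gives continuity in $W^{3,p}$, and Lemma 1 gives (S) and (N). The implicit function theorem gives (b).

*Condition (T).* Away from the supports of the $b_C(\psi_b)$, the function $\psi_b$ is $C^\infty$-close to $\psi_0$, so (T) persists there.

For any vector field $Y$ with $Y\psi=1$ we have $\frac d{dE}\oint f\,dt=\oint\operatorname{div}(fY)\,dt$. Put $z=x+iy$ and use $\psi_z^{-1}\partial_z$, then $\psi_{\bar z}^{-1}\partial_{\bar z}$. This gives
$$T''=\oint\Big(\frac m{|\nabla\psi|^2}+\frac{|\psi_{zz}|^2}{|\psi_z|^4}+\frac{2\psi_{zz}\psi_{z\bar z}}{\psi_z^3\psi_{\bar z}}\Big)dt .$$
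Consider a passage near a saddle with value $E_i$ and exponent $\mu_i$, and rescale by $|E-E_i|^{1/2}$. By dominated convergence, its contribution is asymptotic to that of the quadratic part of $\psi$. That contribution is $\mu_i^{-1}(E-E_i)^{-2}$, the second derivative of the passage time $-\mu_i^{-1}\log|E-E_i|$. The asymptotics are uniform, since $m_b$ is bounded and $\psi_b$ is bounded in $C^{2,1-2/p}$.

Hence $T''>0$ in $U_C$ when $\delta$ is small. So $T$ acquires no new critical point in an old cell. If $C$ splits into several separatrices, each new channel has exactly one fold, and it is nondegenerate. Such a fold has long period, bounded length, and maximal speed bounded below, so it is not of the form excluded in (T).

*Density.* The profiles $(1-1/n)b$ give monotone flows. To obtain a flat profile, cut $F_C'+b_C'$ off to zero within distance $\varepsilon$ of the saddle values of $\psi_b$. Restore the lost integral, which is $O(\varepsilon)$, on adjacent intervals of length $\sqrt\varepsilon$. The profile changes by $O(\varepsilon)$ on a set of length $O(\sqrt\varepsilon)$. By (3) the saddle values move by $o(\varepsilon)$, so the new profile is flat. ∎

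## 4. Rigidity at a saddle

In this section $\psi$ is a flow satisfying (S) and (T), with $m=0$ near the separatrices, and $w$ is a silent mode. Near a separatrix, $\Delta\psi$ is constant and, by (1), $\phi$ is harmonic. Both are therefore real analytic there. Put
$$Y=\psi_{\bar z}^{-1}\partial_{\bar z},\qquad R_n\chi=Y^n(\chi_{\bar z}/\psi_{\bar z})-\chi_{\bar z}\,Y^n(1/\psi_{\bar z}),$$
and define $\bar R_n$ by exchanging $z$ and $\bar z$. Both operators kill affine functions.

**Proposition 3.** *(a) Near each separatrix, $\phi=D\chi$ for a real-analytic function $\chi$.*

*(b) Put $I_n(\gamma)=\ell_\gamma(R_n\chi-\bar R_n\chi)$. If $w\ne0$, then some cell contains a sequence of resonant streamlines, tending to a separatrix, on which $(I_1,I_2,I_3)\neq0$.*

### Step 1. Independence of phases

By Moser's theorem [15], each saddle has analytic coordinates $(\alpha,\beta)$ in which $\psi$ is a function of $\alpha\beta$ and
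$$X=\mu(\alpha\beta)(\alpha\partial_\alpha-\beta\partial_\beta),\qquad\mu(0)>0 .$$

Fix one end of a cell, and let $\varepsilon$ be the distance of $E$ from the separatrix value. The streamline passes alternately through corners, near saddles, and along edges. Mark a transversal on each edge, and mark $|\alpha|=|\beta|$ in each corner. Let $t_j$ be the times at which the marks are crossed.

Each gap between consecutive times has the form $c\log(1/\varepsilon)+c'+o(1)$ with $c>0$. So on the resonant streamline with $\sigma T=2\pi k$,
$$e^{i\sigma t_j}=(c_j+o(1))\,e^{2\pi ik\vartheta_j}\qquad(k\to\infty),$$
where $c_j\neq0$ and the $\vartheta_j\in[0,1)$ are *distinct*. This implies:

> $(*)$ Let the $A_j$ be finite linear combinations of powers $\varepsilon^{l/2}$ with $l\le 2N$. If $\sum_jA_j(\varepsilon)e^{i\sigma t_j}=o(\varepsilon^N)$ along the resonant streamlines, then every $A_j$ is zero.

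Otherwise, dividing by the lowest power present would give a nontrivial combination of the sequences $e^{2\pi ik\vartheta_j}$ that tends to zero.

### Step 2. Proof of (a)

At a saddle, let $\phi^{(j)}$ collect the monomials $\alpha^a\beta^b$ of $\phi$ with $a-b=j$. Then $\sum_j\phi^{(j)}/(j\mu+i\sigma)$ is an analytic solution of $D\chi=\phi$.

Continue these local solutions along the edges by integrating the equation. On each edge, the continuations from its two ends differ by $a_j(E)e^{-i\sigma(t-t_j)}$, with $a_j$ analytic. Hence $\ell_\gamma(\phi)=\sum_ja_j(E)e^{i\sigma t_j}$. Silence and $(*)$ show that all Taylor coefficients of the $a_j$ vanish. So the local solutions fit together.

For (b), assume that $I_1=I_2=I_3=0$ on all resonant streamlines close enough to the separatrices. We will show that $w=0$.

### Step 3. Reduction to residues

Suppose that $\chi$ is not affine near some saddle. Let $\chi^0$ be its lowest nonzero homogeneous part of degree at least two, and call that degree $d+2$. Since $\Delta\psi$ is constant, $D$ maps affine functions to harmonic ones. Hence $(X^0+i\sigma)\chi^0$ is harmonic, where $X^0$ is the linear part of $X$.

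Fix $n\le3$. The function $f=R_n\chi-\bar R_n\chi$ is an analytic function divided by a power of $|\nabla\psi|^2$. At each saddle we can therefore write $f=\sum_{j=j_0}^{j_1}f_j+f^*$. Here $f_j$ is homogeneous of degree $j$ in $(\alpha,\beta)$ and smooth away from $0$, while $f^*$ is $C^{j_1}$ and vanishes to order $j_1$. At our saddle, $j_0=d-2n$, and $f_{j_0}$ is $(R_n-\bar R_n)\chi^0$ computed with the quadratic part of $\psi$.

Scale the coordinates so that a corner is $(\alpha,\beta)=(\rho e^s,\rho e^{-s})$ with $|s|\le s_1=\log(1/\rho)$. Put $\lambda=i\sigma/\mu$ and $h_j(s)=f_j(e^s,e^{-s})$. As $s\to\pm\infty$, $h_j$ has an expansion in the exponentials $e^{(j-2l)|s|}$, $l\geq0$. Since $\lambda\notin\mathbb Z$, integrating it gives
$$\int_{-s_1}^{s_1}e^{\lambda s}\rho^jh_j\,ds=\rho^j\,\mathrm{f.p.}\!\int_{\mathbb R}e^{\lambda s}h_j\,ds+e^{\lambda s_1}A_+(\rho^2)+e^{-\lambda s_1}A_-(\rho^2).$$
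Here f.p. is the finite part, and $A_\pm$ are asymptotic power series.

For $f^*$, use Taylor's formula in $\beta$ when $s>0$ and in $\alpha$ when $s<0$, and extend the resulting integrals to $\alpha=0$ or $\beta=0$. This yields terms of the last two kinds, with an error of arbitrarily high order if $j_1$ is large.

The terms containing $e^{\pm\lambda s_1}$ carry the phases of the adjacent edge marks, as do the integrals along the edges. Only the finite parts carry the phase of the corner mark. So $(*)$ gives
$$\mathrm{f.p.}\int_{\mathbb R}e^{\lambda s}h_{j_0}(s)\,ds=0,\qquad\text{where from now on }\lambda=i\sigma/\mu(0).$$
The same holds in the two adjacent quadrants. By homogeneity, this says that the finite parts along $\mathbb R\pm i\pi/2$ also vanish.

The function $h_{j_0}$ is rational in $e^s$. Each of the linear forms $\psi_{\bar z}$ and $\psi_z$ has exactly one zero in $|\operatorname{Im}s|<\pi/2$. These zeros are non-real and complex conjugate, so they lie on opposite sides of $\mathbb R$. Shifting the contour up and down gives, for $n=1,2,3$,
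$$\operatorname{Res}_{\psi_{\bar z}=0}\,e^{\lambda s}R_n\chi^0\,ds=0,\qquad\operatorname{Res}_{\psi_z=0}\,e^{\lambda s}\bar R_n\chi^0\,ds=0. \tag{4}$$

### Step 4. The residues cannot all vanish

In this step write $\chi$ for $\chi^0$, $X$ for $X^0/\mu(0)$, and $D=X+\lambda$. Then $D$ is injective on polynomials, and
$$\phi:=D\chi=az^{d+2}+b\bar z^{d+2}\ne0.$$

Put $v=Xz$, which is a multiple of $\psi_{\bar z}$. In the complex linear coordinates $(z,v)$ we have $X=v\partial_z+z\partial_v$, and $Y$ is a multiple of $v^{-1}\partial_v$. Write $\bar z=pz+qv$, where $q\ne0$. Applying $X$ gives $\bar v=qz+pv$, and then $z=\bar p\bar z+\bar q\bar v$ gives $\operatorname{Re}(\bar pq)=0$.

Define
$$g=\chi_{vv}=\sum g_iz^{d-i}v^i,\qquad H=Dg=\sum H_iz^{d-i}v^i,\qquad\phi_{vvv}=\sum\Phi_iz^{d-1-i}v^i,$$
with coefficients outside the natural ranges equal to zero. Differentiating $D\chi=\phi$ gives $H=\phi_{vv}-2\chi_{zv}$. Therefore
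$$H_i=(i+1)g_{i+1}+\lambda g_i+(d-i+1)g_{i-1},\qquad(i+1)H_{i+1}=\Phi_i-2(d-i)g_i. \tag{5}$$

After a shift of $s$, the orbit through the pole is a multiple of $(z,v)=(\cosh s,\sinh s)$. Use $v$ as the variable of integration, and put $\pi_n(i)=(i-1)(i-3)\cdots(i-2n+1)$. The first residue in (4) is then a nonzero multiple of
$$r_n=\sum_{i=1}^{2n}\frac{\pi_n(0)-\pi_n(i)}i\,g_{i-1}\,[v^{2n-i}]\Big(e^{\lambda\operatorname{arsinh}v}(1+v^2)^{(d-i)/2}\Big),$$
where $[v^j]$ extracts a Taylor coefficient. For $n=1,2,3$ the weights are $(-1,-1)$, $(3,2,1,0)$ and $-(15,9,5,3,3,5)$. Also
$$e^{\lambda\operatorname{arsinh}v}=1+\lambda v+\tfrac{\lambda^2}2v^2+\tfrac{\lambda(\lambda^2-1)}6v^3+\tfrac{\lambda^2(\lambda^2-4)}{24}v^4+\tfrac{\lambda(\lambda^2-1)(\lambda^2-9)}{120}v^5+\cdots .$$
Using the first identity in (5), we find
$$r_1=-H_0,\qquad r_2=\tfrac\lambda2H_1+\big(\tfrac{\lambda^2}2+d-2\big)H_0 .$$
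Thus $H_0=H_1=0$, that is, $g_1=-\lambda g_0$ and $g_2=\frac12(\lambda^2-d)g_0$. With these values,
$$-6r_3=6H_4+3\lambda H_3+(2\lambda^2+d-6)H_2=0. \tag{6}$$
The second residue gives the same conclusions in the coordinates $(\bar z,\bar v)$, with the same $\lambda$.

*Case $d\le1$.* Here $H=0$, so $g=0$ and $\chi_{\bar z\bar z}=0$. Likewise $\chi_{zz}=0$. Thus $\chi=cz\bar z$, and $0=\Delta D\chi=4c\lambda$, a contradiction.

*Case $d\ge2$.* By (5), $\Phi_0=2dg_0$.

Suppose first that $bp=0$. At $(z,v)=(1,0)$ we then have $\phi=a$ and $\phi_v=\phi_{vv}=\chi_{vv}=0$. The equation $H_0=0$ gives $\chi_v=0$ there. Next, $\phi_v=\chi_z+\chi_{vv}+\lambda\chi_v$ gives $\chi_z=0$, so $\chi=0$ there and $a=0$. The same argument in the conjugate coordinates now gives $b=0$, which is impossible. By symmetry, $a\bar p=0$ is impossible too.

So $a,b,p\neq0$, and we may normalise $g_0=1$. Then $\Phi_i=2d\binom{d-1}i\xi^i$, where $\xi=q/p$ is purely imaginary. From (5),
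$$\begin{aligned}H_2&=(d-1)(d\xi+\lambda),\\ 3H_3&=(d-2)\big(d(d-1)\xi^2+d-\lambda^2\big),\\ 6H_4&=(d-3)\big(\tfrac12d(d-1)(d-2)\xi^3-d(d-1)\xi+\tfrac\lambda2(\lambda^2-5d+4)\big).\end{aligned}$$
Substituting in (6) and dividing by $(d-1)/2$ gives
$$d(d-2)(d-3)\xi^3+2d(2\lambda^2-3)\xi+\lambda\big[2d(d-2)\xi^2+3\lambda^2-d\big]=0 .$$
The conjugate coordinates give the same equation with $\bar\xi=-\xi$ in place of $\xi$. Adding the two shows that the bracket vanishes. But the bracket is negative, since $\xi^2\le0$ and $\lambda^2<0$.

We conclude that $\chi$ is locally affine near every separatrix.

### Step 5. Unique continuation

Extend the locally affine function $\chi$ from a separatrix into an adjacent cell. Since $-\Delta D\chi=mX\chi$, the pair $(D\chi,\,mX\chi)$ satisfies the same local equations as $(\phi,w)$. The difference $(\tilde\phi,\tilde w)$ vanishes near the separatrix. We claim that this vanishing propagates across every streamline $\psi=E_0$ with $T'(E_0)\neq0$.

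Let $s=\pm(\psi-E_0)$, with the sign chosen so that $\tilde\phi=0$ for $s<0$. By (1), on nearby streamlines
$$\|\Delta\tilde\phi\|_{L^2(d\theta)}\le Cs^{-1}\|\tilde\phi\|_{L^2(d\theta)}. \tag{7}$$
In particular $\tilde\phi\in H^2_{\rm loc}$, by Hardy's inequality.

For compactly supported $f$, integration by parts gives $\int e^\varphi|\partial_zf|^2\ge\frac14\int e^\varphi\,\Delta\varphi\,|f|^2$, and the same holds for $\partial_{\bar z}$. Take $e^\varphi=(s+\varepsilon)^{-N}$, with $\varepsilon$ small and $f$ supported in $0\le s\le\varepsilon$. Then $\Delta\varphi\ge cN\varepsilon^{-2}$. Using the inequality twice, and then Hardy's inequality for $e^{\varphi/2}f$, we get
$$\int e^\varphi|\Delta f|^2\ge c\int e^\varphi\big(N\varepsilon^{-2}|\nabla f|^2+N^2\varepsilon^{-4}|f|^2\big)\ge c'\varepsilon^{-2}\int e^\varphi s^{-2}|f|^2 .$$
Apply this to $\tilde\phi$ times a cutoff in $s$ that equals one for $s\le\varepsilon/2$. The weight is constant on streamlines, so the term coming from (7) is absorbed when $\varepsilon$ is small. Letting $N\to\infty$ gives $\tilde\phi=0$ for $s<\varepsilon/2$. This proves the claim.

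By (T), it follows that $\phi=D\chi$ with $\chi$ locally affine everywhere off the folds.

At a fold, let $c\cdot x+c_0$ be the difference of the two affine functions. Since $\phi\in W^{2,r}$, both $D(c\cdot x+c_0)$ and its gradient vanish on the fold. Suppose $c\ne0$. The gradient condition says that $c$ is an eigenvector of a real matrix with eigenvalue $-i\sigma$, so $\operatorname{Re}c$ and $\operatorname{Im}c$ are independent. Then $c\cdot x(t)+c_0=\mathrm{const}\cdot e^{-i\sigma t}$ makes the fold a trajectory of the form excluded in (T). Hence $c=0$, and then $c_0=0$.

So $\chi$ is single-valued and locally affine on all of $M$. On the torus it is therefore constant. In a domain, $\chi=c\cdot x+c_0$ and $D\chi=0$ on $\partial M$. If $c\ne0$, the boundary either lies in a line or has the excluded form. So $\chi$ is again constant, and $w=-\Delta D\chi=0$. This proves Proposition 3. ∎

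## 5. Proof of the theorem

Lemma 1 gives everything except density. Suppose that $N_u<\kappa$ on a neighbourhood of $\psi_0$ in $\mathcal S$.

### 5.1. A base flow and its perturbations

Shrink $\varepsilon_0$. By Lemmas 1(b) and 2(c), $N_u(\psi_b)<\kappa$ for all $b\in\mathcal B$. Let $\mathcal U\subset\mathcal B$ be the nonempty open set on which $N_u$ is maximal. Then $\Sigma(\psi_b)\neq\emptyset$ on $\mathcal U$.

For each $b\in\mathcal U$ and $\sigma\in\Sigma(\psi_b)$ there is a nonzero *silent* mode in $L^2$. To see this, approximate by monotone flows and apply Lemma 1(c). Resonant streamlines with $T'\ne0$ persist, and the $\phi_n$ converge uniformly, so the conditions $\ell_\gamma=0$ pass to the limit. On $\partial M$ the condition is trivial.

Call folds, centres and $\partial M$ *special*. Among all flat $b\in\mathcal U$ and all $\sigma\in\Sigma(\psi_b)$, choose $(b_*,\sigma_*)$ to minimise the number of resonant special streamlines in $\operatorname{supp}m_b$. Write $\psi_*=\psi_{b_*}$.

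Let $\mathcal N$ be a small compact neighbourhood of $\operatorname{supp}m_*$ made of finitely many invariant annuli and discs. By (T), resonant streamlines accumulate only at separatrices. So we may assume that those in $\mathcal N$ all lie in $\operatorname{supp}m_*$.

Let $\Lambda_C$ be a punctured neighbourhood of the saddle values of $\psi_*|_{U_C}$. Take it so small that the streamlines in $U_C$ at these levels avoid $\mathcal N$ and have $T'\neq0$. A level is resonant if one of these streamlines is, and the resonant levels are discrete in $\Lambda_C$. On all these streamlines a silent mode has $\phi=D\chi$ with $\chi$ smooth, by division of Fourier coefficients.

A *bump* is a function $0\le\zeta\in C_c^\infty(\Lambda_C)$ whose support contains no resonant level. Fix $\zeta_C\in C_c^\infty(E_C-\delta/2,E_C+\delta/2)$ of integral one, supported where $F_C'+b_{*,C}'>0$. Define $b_\zeta$ by $b_\zeta'=\zeta-(\int\zeta)\zeta_C$. Given bumps $\zeta_1,\dots,\zeta_J$, put
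$$b(u)=b_*+\sum_ju_jb_{\zeta_j},\qquad\psi_u=\psi_{b(u)}.$$
Equation (2) defines $\psi_u$ for all small $u\in\mathbb R^J$. For $u\ge0$, the profile $b(u)$ is flat and lies in $\mathcal U$. Let $\mathcal N'$ be a finite union of non-resonant closed annuli, disjoint from $\mathcal N$, whose interior carries the bumps.

The minimal choice of $(b_*,\sigma_*)$ has the following consequence.

> $(**)$ If $u\ge0$ is small and $\sigma\in\Sigma(\psi_u)$ is close to $\sigma_*$, then every resonant special streamline in $\mathcal N$ continues to a resonant special streamline for $(\psi_u,\sigma)$.

Indeed, no new ones can appear in $\mathcal N\cup\mathcal N'$, and their number cannot drop.

### 5.2. Reduction to finite dimensions

**Lemma 4.** *There are $r\in(1,2)$ and a finite-dimensional space $\mathcal K\subset L^r(\mathcal N)$, both independent of the bumps, such that $\mathcal K$ contains all $L^r$ neutral modes of $(\psi_*,\sigma_*)$. Moreover there are diffeomorphisms $\Theta_{u,\sigma}$ of $M$ and linear maps $W_{u,\sigma}:\mathcal K\to L^r(\mathcal N\cup\mathcal N')$, smooth in $(u,\sigma)$ and equal to the identity at $(0,\sigma_*)$, with the following property. For $(u,\sigma)$ as in $(**)$, every $L^2$ neutral mode satisfies $w\circ\Theta_{u,\sigma}=W_{u,\sigma}a$ for some $a\in\mathcal K$.*

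*Proof. Straightening.* The field $X/\Omega$ generates a smooth circle action on each cell, including at a centre. Nearby circle actions are conjugate by averaging, smoothly in parameters. Composing with a relabelling of the orbits, we obtain $\Theta$ with three properties on $\mathcal N\cup\mathcal N'$:

* it conjugates the circle actions of $\psi_*$ and $\psi_u$;
* it sends each resonant special streamline to its special continuation;
* it sends each other resonant streamline to its resonant continuation.

On $\mathcal N$ we fix this construction once, as a smooth function of $\sigma$ and of the stream function near $\mathcal N$. We extend $\Theta$ to $M$ by a cutoff and pull everything back. Then $G:L^r\to W^{2,r}$ depends smoothly on $(u,\sigma)$.

Put $d_k=k\Omega+\sigma$. Under $(**)$, its zeros do not move. They are simple, except that they are double, in the distance variable, at folds and centres. For other $(u,\sigma)$ we restore this property by subtracting from $d_k$ its value at the resonant special streamline times a cutoff.

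Define
$$\mathcal Tw=\sum_k\frac{k\Omega}{d_k}\,[m\phi_k]^\circ\,e^{ik\theta},\qquad\phi=Gw .$$
Here $[\cdot]^\circ$ subtracts, with a cutoff, the value at each simple zero of $d_k$ and the first-order Taylor polynomial at each zero on a fold. For a neutral mode the subtracted terms vanish by (1), so $w=\mathcal Tw$.

Only finitely many $d_k$ have zeros, and the other multipliers are uniformly bounded. By Hardy's inequalities, $\mathcal T$ is bounded on $L^r$ for $1<r<2$, and it is smooth in $(u,\sigma)$. At a centre, with radial variable $\rho$, we use $\|\phi_k/\rho^2\|_r\le C\|\nabla\phi/\rho\|_r\le C\|\phi\|_{W^{2,r}}$, valid for $k\ne0$.

*Fredholm property.* We show that $1-\mathcal T_*$ is Fredholm on $L^r(\mathcal N)$ for suitable $r$, where $\mathcal T_*$ is the operator at $(0,\sigma_*)$. Let $Q$ project onto the resonant Fourier mode within distance $\varepsilon$ of each resonant fold or centre. Up to finite rank, $(1-Q)\mathcal T_*$ factors through the compact embedding $W^{2,r}\subset H^1$. So it suffices to treat $1-Q\mathcal T_*Q$.

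At a fold with transverse coordinate $\rho$, the equation $-\Delta\phi=fe^{ik\theta}$ gives $\phi_k''=-a(\rho)f$ plus terms controlled by $\|\phi\|_{H^1}$, with $a$ smooth. On each side of the fold, $Q\mathcal T_*Q$ is therefore
$$f\mapsto c\rho^{-2}\int_0^\rho(\rho-\rho')f(\rho')\,d\rho',$$
up to a compact operator and an operator of norm $O(\varepsilon)$.

At a centre, take coordinates that linearise the circle action. The leading part of the Green function is $-\frac1{2\pi}\log|B(x-x')|$ for a constant matrix $B$. Project it onto the mode $k\neq0$ in both variables. The result depends only on $\rho'/\rho$ and is $O(\min(\rho/\rho',\rho'/\rho))$, as one sees by subtracting the value at the origin in the smaller variable. The same subtraction bounds the projected remainder by $C\min(\rho,\rho')$, which contributes an operator of norm $O(\varepsilon)$.

In both cases the model operator has the form
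$$f\mapsto\int_0^\varepsilon\mathsf k(\rho'/\rho)f(\rho')\,\frac{d\rho'}\rho\qquad\text{on }L^r(\rho^{e-1}d\rho).$$
At a fold, $e=1$ and $\mathsf k(s)=c(1-s)_+$. At a centre, $e=2$ and $|\mathsf k(s)|\le C\min(s^2,1)$.

In the variable $\log\rho$ this is a Wiener–Hopf operator with integrable kernel. By Krein's theorem [9], the identity minus such an operator is Fredholm on $L^r$ if its symbol has no zero. Here the symbol is
$$1-\int_0^\infty\mathsf k(s)s^{-\nu}\,ds,\qquad\operatorname{Re}\nu=e/r .$$
It is analytic in the strip $e/2<\operatorname{Re}\nu<e$ and tends to $1$ along vertical lines, so it has only countably many zeros. Choose $r$ to avoid them. By dilation invariance the model does not depend on $\varepsilon$, so the $O(\varepsilon)$ errors preserve the Fredholm property.

*Reduction.* Let $\mathcal K=\ker(1-\mathcal T_*)$. Choose a bounded $R$ with $R(1-\mathcal T_*)=1-\pi$, where $\pi$ projects onto $\mathcal K$. Define $w=W_{u,\sigma}a$ by
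$$\pi(w|_{\mathcal N})+R\big((w-\mathcal Tw)|_{\mathcal N}\big)=a,\qquad(w-\mathcal Tw)|_{\mathcal N'}=0. \tag{8}$$
At $(0,\sigma_*)$ this system is triangular with the identity on the diagonal, because $m_*=0$ on $\mathcal N'$. So it is smoothly invertible nearby. ∎

### 5.3. First variation of the resonance conditions

Let $\gamma$ be a resonant streamline of $\psi_*$ close to a separatrix, at a level $E_\gamma\in\Lambda_C$. Let $\gamma(u,\sigma)$ be its resonant continuation, with time measured from a fixed transversal. Define the smooth function
$$\Psi_\gamma(u,\sigma,a)=\ell_{\gamma(u,\sigma)}\Big(G\big[(W_{u,\sigma}a)\circ\Theta_{u,\sigma}^{-1}\big]\Big).$$
It vanishes when $(u,\sigma,a)$ comes from a silent mode.

**Lemma 5.** *Let $a\in\mathcal K$ be a silent mode. The derivative of $\Psi_\gamma$ at $(0,\sigma_*,a)$ along a bump $\zeta$ in $\Lambda_C$ is $\int\zeta(E)V_\gamma(E)\,dE$. The function $V_\gamma$ is smooth on $\Lambda_C\setminus\{E_\gamma\}$ and smooth up to $E_\gamma$ from each side. The jump of its $(n+1)$-st derivative at $E_\gamma$ is a nonzero multiple of $I_n(\gamma)$.*

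*Proof.* On a resonant streamline of $\psi_u$, the integral of $e^{i\sigma t}(X_u+i\sigma)\chi$ is zero. Subtract this integral from $\Psi_\gamma$. The resulting integrand vanishes identically at $u=0$, so
$$\dot\Psi_\gamma=\ell_\gamma\big(\dot\phi-\{\dot\psi,\chi\}\big).$$

The variation is a superposition, with weight $\zeta(E)$, of the responses to unit steps in the profile at the levels $E$. By (2) and (8), in the region under consideration the response to one step satisfies
$$-\Delta\dot\psi=1_{\psi>E}+\text{const},\qquad-\Delta\dot\phi=\{1_{\psi>E},\chi\}+\text{const}.$$
These sources move with $E$ only in a region where $m_*=0$, at positive distance from $\mathcal N$. So the variations on $\mathcal N$ of $\psi$, of $\Theta$ and of the solution of (8) are smooth in $E$. Their potentials near $\gamma$ are smooth in $E$ too.

Hence $V_\gamma$ is smooth unless the streamline $\gamma_E$ in the cell of $\gamma$ approaches $\gamma$. Its singular part comes from convolving the two sources with $\Gamma=-\frac1{2\pi}\log|z|$. Integrate by parts in the convolution for $\dot\phi$, and use the coarea formula. Modulo smooth functions,
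$$-V_\gamma'(E)=\frac i{2\pi}\oint_\gamma e^{i\sigma t}\oint_{\gamma_E}\Big(\frac{\chi_{\bar z}(x')-\chi_{\bar z}(x)}{z-z'}-\frac{\chi_z(x')-\chi_z(x)}{\bar z-\bar z'}\Big)\,dt'\,dt .$$

On $\gamma_E$ we have $dt'=dz'/(2i\psi_{\bar z})=-d\bar z'/(2i\psi_z)$. The inner integrals are thus Cauchy integrals with analytic densities on an analytic curve. By contour deformation, their values on the two sides extend smoothly across the curve and differ by a residue.

For the first term, this difference is
$$\pm\frac1{2i}\,\frac{\chi_{\bar z}(x_E)-\chi_{\bar z}(x)}{\psi_{\bar z}(x_E)},$$
where $x_E$ is the complex point with the same $z$-coordinate as $x$ and with $\psi(x_E)=E$. This point moves with $E$ along the field $Y$. So the $n$-th derivative at $E=E_\gamma$ is $\pm R_n\chi/2i$. The second term gives $\mp\bar R_n\chi/2i$. ∎

### 5.4. Conclusion

We finish with a dimension count, in the spirit of Henry's transversality arguments in infinite codimension [8].

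Let $\mathcal E\subset\mathcal K$ be the subspace of silent modes, and let $a\in\mathcal E$ be a unit vector. By Proposition 3 and Lemma 5, one cell contains infinitely many $\gamma$ for which $V_\gamma$ is singular at $E_\gamma$ and smooth elsewhere. These functions are linearly independent. They remain independent as functionals on bumps, because only a discrete set of levels is excluded.

We can therefore choose finitely many streamlines and bumps such that, with $\Psi=(\Psi_\gamma)_\gamma$,
$$\operatorname{rank}_{\mathbb R}\partial_u\Psi(0,\sigma_*,a)>1+\dim_{\mathbb R}\mathcal K. \tag{9}$$
This condition is open in $a$, and it is preserved when further streamlines and bumps are added. By compactness, one finite choice gives (9) for every unit vector $a\in\mathcal E$. Fix that choice, with $J$ bumps.

Near each point $(0,\sigma_*,a)$, the zero set of $\Psi$ in $\mathbb R^J\times\mathbb R\times\mathcal K$ lies in a submanifold of dimension less than $J$. So the compact set of these points has a neighbourhood $\mathcal O$ such that $\mathcal O\cap\{\Psi=0\}$ projects to a null set in $\mathbb R^J$. Choose $u_n\to0$ with positive entries, outside this null set.

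By Lemma 1(c), along a subsequence there are $\sigma_n\in\Sigma(\psi_{u_n})$ with $\sigma_n\to\sigma_*$. Each has a nonzero silent mode, by Section 5.1. By Lemma 4 and rescaling, these modes come from unit vectors $a_n\in\mathcal K$ with $\Psi(u_n,\sigma_n,a_n)=0$.

Pass to a limit $a_n\to a$. The modes converge to $a$ in $L^r$, so their stream functions converge uniformly and $a$ is a silent mode. Hence $(u_n,\sigma_n,a_n)\in\mathcal O$ for large $n$. This contradicts the choice of $u_n$ and proves the theorem. ∎

## 6. Examples

This section illustrates the hypotheses and is not used in the proof.

**The unstable disc for non-parallel flows.** Put $B=(1-P)\sqrt m\,G^{1/2}$. Comparing $BB^*$ with $B^*B$ shows that $L$ on $\mathcal H$ has the same index as
$$\int_M|\nabla\phi|^2-m|\phi-P\phi|^2 .$$
Suppose that a flow on the torus is periodic under a finer lattice. Suppose that its non-contractible streamlines fill a region $O$ and are invariant under a vector $e$ of that lattice. If $k\cdot e\notin2\pi\mathbb Z$, then $Pe^{ik\cdot x}=0$ on $O$. So $e^{ik\cdot x}$ is a negative direction whenever
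$$|k|^2<\frac1{|M|}\int_Om .$$
Different Bloch classes are orthogonal, so each class containing such a $k$ contributes to $\kappa$. For a sinusoidal shear flow this is exactly the unstable disc of [5].

**Two-mode eigenfunctions.** Let $\psi=\cos(k\cdot x)+a\cos(l\cdot x)$, with $|k|=|l|$, $k\nparallel l$ and $0<a<1$. Put $\varkappa^2=((1+a)^2-E^2)/4a$. The periods are multiples of the complete elliptic integral $\mathbf K(\varkappa)$ in the discs, and of $\varkappa^{-1}\mathbf K(1/\varkappa)$ in the channels. So (S) and (T) hold.

For $\cos y+a\cos x$ on the torus of size $2\pi N\times2\pi$, with $a$ small, (N) also holds, and $\kappa=2(N-1)$. Indeed, on $2\pi$-periodic functions $L\ge0$, with kernel in $\mathcal H$ spanned by $\tau$. On the other Bloch classes the form converges to that of $\cos y$ as $a\to0$.

**Planar flows of large even index.** Let $j_{k,i}$ denote the positive zeros of the Bessel function $J_k$. Take $j_{1,n}<R<j_{2,n}$ with $R$ not a zero of any $J_k$. Consider
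$$\psi=J_0(r)-J_0(R)+\varepsilon J_3(r)\cos3\theta$$
inside its zero curve near $r=R$. Here $m=1$. As $\varepsilon\to0$, the projection $P$ converges strongly to the radial average. So for small $\varepsilon\ne0$, (N) holds and
$$\kappa=2\,\#\{(k,i):\ k\ge1,\ j_{k,i}<R\}.$$

Conditions (S) and (T) hold for three reasons. First, $(J_1/r)'=-J_2/r$, and the zeros of $J_1$ and $J_2$ interlace. Second, near each circle $r=j_{1,i}$ the rescaled flow converges to a pendulum, whose period is strictly monotone. Third, the folds and the boundary are non-circular curves with threefold symmetry, so they are not ellipses.

The parity criterion of [12] does not apply to these flows. The theorem gives exactly $\kappa$ unstable eigenvalues for an open dense set of nearby flows in $\mathcal S$.
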